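\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Simultaneous background and reflectivity identification\\ in seismic imaging using single scattering data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In seismic imaging, both the background wave speed and the reflectivity must be found from singly scattered waves. We prove global uniqueness for this identification problem in every dimension $n\ge2$. First, we factor the data at one frequency into the scattering matrix of the background and a self-adjoint focusing operator, which is strictly positive when the reflectivity is nonnegative and nonzero. Then we separate the two factors. This identifies both unknowns for every bounded background that is homogeneous outside a ball, provided the reflectivity has one sign, has one sign on an outer shell, or is generic. No smallness is needed, and the sources and receivers may lie in arbitrarily small open sets. The result also holds without the single scattering approximation. Finally, for smooth speeds and generic rough reflectivities, we show that echoes recorded on one open set during a time $2D$ determine the speed up to travel time $D$ from that set.
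\end{abstract}

\section{Introduction}

\subsection{Previous results}

Reflection seismology probes the subsurface with waves whose sources and receivers lie outside the region of interest. The usual model splits the medium into a background speed $c$, which transports the waves, and a reflectivity $r$, which scatters them once. The direct wave is discarded. The remaining single scattering, or Born, data are linear in $r$ and nonlinear in $c$. Neither function is known, and they have to be recovered together \cite{StolkdeHoop,Symes}. We call this the \emph{identification problem}.

When the background is known and smooth, the recovery of the singularities of $r$ is well understood. Beylkin \cite{Beylkin} treated media without caustics. Caustics were allowed by Rakesh \cite{Rakesh}, by Nolan and Symes \cite{NolanSymes}, and by ten Kroode, Smit and Verdel \cite{tKSV}. The analytic setting is studied in \cite{Busch}.

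In practice the background is found by \emph{migration velocity analysis}: one changes $c$ until a single reflectivity explains all of the data \cite{StolkdeHoop,Symes}. This presumes that a wrong background cannot pass the test. Symes \cite{Symes} reviews the theory, which is most complete for layered media. To our knowledge, uniqueness of the pair $(c,r)$ has remained open for general laterally varying media.

The closest uniqueness theorems start from travel times rather than waves. Kurylev, Lassas and Uhlmann \cite{KLU} recover a compact manifold of dimension $n\ge3$ from the lengths and end directions of all its once-broken geodesics. Their result was extended to Finsler metrics with a convex foliation in \cite{dHILS} and to simple surfaces in \cite{ILS}. De Hoop, Holman, Iversen, Lassas and Ursin \cite{Dix} recover the speed from the wave fronts of individual point diffractors. These theorems compare two media for which all such kinematic data are given and agree. Equality of Born data does not directly provide this. For instance, a smooth reflectivity produces no reflected singularities at all.

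\subsection{Our approach: dividing by a positive focusing operator}

Our problem and our main idea have analogues in the work of Courdurier, Monard, Osses and Romero \cite{CMOR} on SPECT, where an attenuation $a$ and a source $f$ are both unknown. They observe that the once-scattered photons are emitted by a product $a\cdot M[a,f]$. The first factor depends only on the medium. The second, their focused transform, is linear in $f$ and strictly positive as soon as $f\ge0$ and $f\not\equiv0$. Dividing by it makes the leading part of the problem triangular: the medium comes first and the source second. They carry this out for the linearized problem with small attenuation.

We show that singly scattered waves have the same structure, with operators in place of functions. Put $m=c^{-2}$. The data at one frequency determine the product
\[
E=S[m]\,M[m,r],
\]
where $S[m]$ is the scattering matrix of the background. The operator $M[m,r]$ is linear in $r$, and it is strictly positive when $r\ge0$ and $r\not\equiv0$. Since $S[m]$ is unitary, $M[m,r]=(E^*E)^{1/2}$ can then be read from the data. The division therefore needs neither linearization nor smallness.

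We have three goals. The first is global uniqueness of the pair $(m,r)$, including for reflectivities that change sign (Theorem \ref{thm:main}). The second is an explicit and stable recovery of $S[m]$ (Theorem \ref{thm:stab}). The third is to recover the speed from a finite recording, when the medium is known only where the instruments are (Theorem \ref{thm:time}).

Several ingredients have precedents. Factorizations of far field operators underlie the methods of \cite{KG}. Positivity up to finitely many dimensions, as in Proposition \ref{prop:sign}, is the principle behind the monotonicity method of \cite{GH}. Both works take the background as known. In physics, $E^*E$ is the time reversal operator of \cite{PF}, and $M$ is a generalized Wigner--Smith operator \cite{WS}. Related matrices are used to correct aberrations in seismic images \cite{Touma}. Proposition \ref{prop:rank} is an analogue of the finite rank theorems of \cite{Luecking,AR}. Its proof uses the solutions of Sylvester and Uhlmann \cite{SU} and of Bukhgeim \cite{Buk}. In the plane we use a phase with several critical points, as in \cite{IUY}, and we average over their position, as in \cite{BIY}.

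Section 2 introduces the model and its operators. Section 3 defines the measurements and factors them. Section 4 states the results and then proves them. Section 5 gives an example and describes what is left open.

\section{Model description}

\subsection{Notation and functional framework}

Fix $n\ge2$, a frequency $k>0$ and an open ball $B\subset\R^n$ centered at the origin. Functions on $B$ are extended by zero. Inner products are linear in the first argument.

A \emph{background} is a real function $m\in L^\infty(\R^n)$ equal to $1$ outside $B$. Physically $m=c^{-2}$, but its positivity will not be used. We write $q=k^2(m-1)$. A \emph{reflectivity} is a real function $r\in L^\infty(B)$. Objects attached to a second pair $(\tilde m,\tilde r)$ carry a tilde.

Let $\Phi$ be the outgoing fundamental solution of $-\Delta-k^2$. Define compact operators $G_0:L^2(B)\to L^2(B)$ and $T_0:L^2(\Sp)\to L^2(B)$ by
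\[
G_0f=(\Phi*f)|_B,\qquad
T_0h(x)=\Big(\frac{\pi k^{n-2}}{(2\pi)^n}\Big)^{1/2}\int_{\Sp}e^{ik\theta\cdot x}h(\theta)\,d\theta .
\]
With this normalization, the plane wave formula for $\Im\Phi$ reads
\begin{equation}\label{eq:optical}
G_0-G_0^*=iT_0T_0^*.
\end{equation}

We use the following classical facts.

\begin{lemma}\label{lem:facts}
Let $m$ be a background.
\begin{itemize}
\item[a)] The operators $I-G_0q$ and $I-qG_0$ are invertible on $L^2(B)$. If $f\in L^2(B)$ and $T_0^*f=0$, then $\Phi*f=0$ outside $\overline B$ \textup{(}Rellich's lemma\textup{)}. See \cite{CK}.
\item[b)] A solution of $(\Delta+k^2m)u=0$ in $B$ that vanishes on a set of positive measure is zero \cite{dFG}.
\item[c)] For each ball $B_0\subset B$, the solutions in $2B$ satisfy
\[
\|u\|_{L^2(B)}\le C\|u\|_{L^2(B_0)}^{\beta}\|u\|_{L^2(2B)}^{1-\beta}.
\]
Here $C$ and $\beta\in(0,1)$ depend only on $k$, the balls and a bound for $\|m\|_\infty$ \cite{ARRV}.
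\item[d)] If $n\ge3$, $\zeta\in\mathbb C^n$, $\zeta\cdot\zeta=0$ and $|\zeta|$ is large, there is a solution $e^{\zeta\cdot x}(1+\psi_\zeta)$ in $2B$ with $\|\psi_\zeta\|_{L^2(2B)}\le C/|\zeta|$ \cite{SU}.
\end{itemize}
\end{lemma}

\subsection{Operators appearing in the inverse problem}

The first operator below sends an incident wave to the total field in $B$. The second sends a source in $B$ to a multiple of the far field that it radiates through the background.

\begin{definition}[Scattering matrix]
For a background $m$ we put
\[
T=T[m]=(I-G_0q)^{-1}T_0,\qquad T^\sharp=T_0^*(I-qG_0)^{-1}.
\]
The scattering matrix of $m$ is
\[
S=S[m]=I+iT_0^*qT=I+iT^\sharp qT_0 .
\]
\end{definition}

The next operator plays the part of the focused transform of \cite{CMOR}.

\begin{definition}[Focusing operator]
For a background $m$ and a reflectivity $r$ we put $M=M[m,r]=T^*rT$. This is a compact self-adjoint operator on $L^2(\Sp)$, and
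\[
\ip{Mh}{h}=\int_B r\,|Th|^2\,dx .
\]
\end{definition}

\subsection{Properties of the operators}

The following statements are standard. We prove them because the exact form of the identities matters.

\begin{lemma}\label{lem:S}
Let $m$ and $\tilde m$ be backgrounds.
\begin{itemize}
\item[a)] $S$ is unitary, $S-I$ is compact, $T^\sharp=ST^*$, and
\begin{equation}\label{eq:diff}
S^*\tilde S=I+ik^2\,T^*(\tilde m-m)\tilde T .
\end{equation}
\item[b)] If $Th$ vanishes on a set of positive measure, then $h=0$.
\item[c)] Every solution of $(\Delta+k^2m)u=0$ near $\overline B$ lies in the $L^2(B)$ closure of the range of $T$.
\end{itemize}
\end{lemma}

\begin{proof}
a) We have $T^*=T_0^*(I-qG_0^*)^{-1}$. By \eqref{eq:optical},
\[
ST^*=T^*+T^\sharp\big[(I-qG_0^*)-(I-qG_0)\big](I-qG_0^*)^{-1}=T^\sharp .
\]
Hence $SS^*=S-iST^*qT_0=S-iT^\sharp qT_0=I$. As $S-I$ is compact, $S$ is unitary. Next, insert $T_0^*=T^\sharp(I-qG_0)$ and $T_0=(I-G_0\tilde q)\tilde T$ in
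\[
\tilde S-S=i\big(T_0^*\tilde q\tilde T-T^\sharp qT_0\big).
\]
This gives $\tilde S-S=iT^\sharp(\tilde q-q)\tilde T$, which is \eqref{eq:diff}.

b) The function $Th$ solves $(\Delta+k^2m)u=0$ in $B$, so it is zero by Lemma \ref{lem:facts}b. Then $T_0h=(I-G_0q)Th=0$. The Fourier transform of the measure $h\,d\theta$ is entire and vanishes on an open set, so $h=0$.

c) Let $T^*f=0$. Then $T^\sharp f=0$, so $v=\Phi*(I-qG_0)^{-1}f$ vanishes outside $\overline B$. Since $v\in H^2(\R^n)$ and $f=-(\Delta+k^2m)v$, integration by parts gives $\ip{f}{u}=0$.
\end{proof}

\section{Inverse problem}

\subsection{Measurements at one frequency}

Let $O_s$ and $O_r$ be nonempty open subsets of $\R^n\setminus\overline B$. They hold the sources and the receivers, and they may be disjoint. For $f\in C_c^\infty(O_s)$, the direct wave $u_0$, the singly scattered wave $u_1$ and the exact wave $u$ are the outgoing solutions of
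\begin{align*}
-(\Delta+k^2m)u_0&=f,\\
-(\Delta+k^2m)u_1&=k^2ru_0,\\
-(\Delta+k^2(m+r))u&=f.
\end{align*}

\begin{definition}
The single scattering data and the exact scattering data are the maps
\[
\A_1[m,r]:f\mapsto u_1|_{O_r},\qquad \A_\infty[m,r]:f\mapsto (u-u_0)|_{O_r}.
\]
\end{definition}

The identification problem asks whether $\A_1[m,r]$ determines $(m,r)$. The direct wave $u_0$ is not part of either data set. The map $\A_\infty$ also describes a time-lapse survey in which only the change of the response is kept and the baseline medium is unknown.

\subsection{Factorization of the measurements}

The unitary operator $S[m]^*S[m+r]$ differs from $I$ by a compact operator. We can therefore write it as $e^{i\Theta}$, where $\Theta=\Theta[m,r]$ is compact and self-adjoint with spectrum in $(-\pi,\pi]$. Put
\[
S'=Se^{i\Theta/2},\qquad M'=\sin(\Theta/2).
\]

\begin{proposition}\label{prop:fact}
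The map $\A_1[m,r]$ determines $E=SM$, and the map $\A_\infty[m,r]$ determines $S'M'$.
\end{proposition}

\begin{proof}
Put $\Phi_y=\Phi(\cdot-y)|_B$. The kernel of $\A_j$ is $\int_B\Phi_x\,W_j\Phi_y\,dz$, where
\begin{align*}
W_1&=k^2(I-qG_0)^{-1}r(I-G_0q)^{-1},\\
W_\infty&=q_1(I-G_0q_1)^{-1}-q(I-G_0q)^{-1},\qquad q_1=q+k^2r .
\end{align*}
This kernel is real analytic on the connected set $(\R^n\setminus\overline B)^2$, so it is known there. For $y=-R\theta$ and $R\to\infty$, the function $R^{(n-1)/2}e^{-ikR}\Phi_y$ tends uniformly to a fixed nonzero multiple of $e^{ik\theta\cdot z}$. Hence $T_0^*W_jT_0$ is known. By Lemma \ref{lem:S},
\[
T_0^*W_1T_0=k^2T^\sharp rT=k^2SM,\qquad iT_0^*W_\infty T_0=S[m+r]-S[m]=2iS'M'. \qedhere
\]
\end{proof}

\subsection{Measurements during a finite time}\label{ssec:time}

We also consider media that need not be homogeneous anywhere. A \emph{smooth speed} is a function $c\in C^\infty(\R^n)$ bounded above and below by positive constants. Its travel time metric is $g=c^{-2}dx^2$, and we put $P=c^{-2}\partial_t^2-\Delta$.

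Let $O\subset\R^n$ be a nonempty open set, let $D>0$ and let $r\in L^\infty(\R^n)$. For $f\in C_c^\infty((0,2D)\times O)$, solve
\[
Pu_0=f,\qquad Pu_1=-r\,\partial_t^2u_0,\qquad u_0=u_1=0\ \text{ for }t\le0 .
\]
The data are the map $\mathcal B[c,r]:f\mapsto u_1|_{(0,2D)\times O}$.

\section{Main results and proofs}

\subsection{Main theorems}

The first step is to separate a unitary factor from a self-adjoint one. A condition weaker than positivity is enough for this.

\begin{definition}
A compact self-adjoint operator $M$ is \emph{unpaired} if the eigenspaces $\ker(M-\mu)$ for which $\ker(M+\mu)\ne\{0\}$ together span a finite dimensional space. The value $\mu=0$ is included.
\end{definition}

\begin{proposition}\label{prop:divide}
Let $U,\tilde U$ be unitary operators with $U-I$ and $\tilde U-I$ compact, and let $M,\tilde M$ be compact and self-adjoint. If $UM=\tilde U\tilde M$ and $M$ is unpaired, then $\tilde U-U$ has finite rank.
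\end{proposition}

The second step shows that an ambiguity of finite rank is harmless.

\begin{proposition}\label{prop:rank}
Let $m,\tilde m$ be backgrounds and let $b\in L^\infty(B)$. If $T^*b\tilde T$ has finite rank, then $b=0$.
\end{proposition}

It remains to decide when the operators in Proposition \ref{prop:fact} are unpaired. We give an explicit condition and a generic one.

\begin{definition}\label{def:sign}
A reflectivity $r$ has an \emph{outer sign} if, possibly after replacing $r$ by $-r$, one of the following holds.
\begin{itemize}
\item[a)] $r\ge0$ and $r\not\equiv0$.
\item[b)] There are a nonempty open set $\Omega\subset B$, a compact set $K\subset\Omega$ and $\delta>0$ such that $r\ge\delta$ on $\Omega\setminus K$ and $r\ge0$ outside $\Omega$.
\end{itemize}
\end{definition}

In case b) the values of $r$ on $K$ are arbitrary. For example, every $r\in C(\overline B)$ without zeros on $\partial B$ has an outer sign.

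\begin{proposition}\label{prop:sign}
If $r$ has an outer sign, then $M$ and $M'$ are unpaired for every background.
\end{proposition}

\begin{proposition}\label{prop:generic}
For each background $m$ there is a set $\mathcal E(m)$ of reflectivities with the following properties.
\begin{itemize}
\item[a)] If $r\notin\mathcal E(m)$, then $M$ and $M'$ are unpaired.
\item[b)] Let $r_0,\rho$ be reflectivities with $\rho\ge0$ and $\rho\not\equiv0$. Then $r_0+t\rho\in\mathcal E(m)$ for at most countably many $t\in\R$.
\item[c)] $\mathcal E(m)$ is meagre in $L^\infty(B)$, and its intersection with $C^l(\overline B)$ is meagre there, for $0\le l\le\infty$.
\end{itemize}
\end{proposition}

These steps give our main result. It places no condition on the competing pair.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $k>0$ and $j\in\{1,\infty\}$. Let $m$ be a background, and let $r$ be a reflectivity that has an outer sign or lies outside $\mathcal E(m)$. If a background $\tilde m$ and a reflectivity $\tilde r$ satisfy
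\[
\A_j[\tilde m,\tilde r]=\A_j[m,r],
\]
then $\tilde m=m$ and $\tilde r=r$.
\end{theorem}

In particular, one positive scatterer, however small or smooth, identifies the whole background. For nonnegative reflectivities the division is explicit and H\"older stable.

\begin{theorem}\label{thm:stab}
If $r\ge0$ and $r\not\equiv0$, then in the strong operator topology
\[
S=\lim_{\eta\downarrow0}E(E^*E+\eta)^{-1/2}.
\]
Suppose moreover that $\tilde r\ge0$, that $m,\tilde m,r,\tilde r$ are bounded by $\Lambda$, and that $r\ge1/\Lambda$ on a ball $B_0\subset B$. Then
\[
\|S-\tilde S\|\le C\|E-\tilde E\|^{\alpha},
\]
where $C$ and $\alpha>0$ depend only on $k$, $\Lambda$, $B$ and $B_0$.
\end{theorem}

Our last result concerns the measurements of Subsection \ref{ssec:time}. We write $C_b^l(\R^n)$ for the Banach space of real functions with bounded continuous derivatives up to order $l$.

\begin{theorem}\label{thm:time}
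Let $n\ge2$ and $0\le l<\infty$. Fix a smooth speed $c$, a nonempty open set $O$ and $D>0$. The following holds for every $r$ in a residual subset of $C_b^l(\R^n)$. Suppose that $\tilde c$ is a smooth speed with $\tilde c=c$ on $O$, that $\tilde r\in L^\infty(\R^n)$, and that
\[
\mathcal B[\tilde c,\tilde r]=\mathcal B[c,r].
\]
Then $\tilde c=c$ on $\{x:\operatorname{dist}_g(x,O)<D\}$.
\end{theorem}

Caustics and trapped rays are allowed. By finite speed of propagation, the data do not depend on the medium at travel time greater than $D$ from $O$, so the region is optimal.

\subsection{Proofs}

We prove the four propositions in order and deduce Theorems \ref{thm:main} and \ref{thm:stab}. The proof of Theorem \ref{thm:time} is independent of them and comes last.

\begin{proof}[\bf Proof of Proposition \ref{prop:divide}]
Put $J=U^*\tilde U$. The operator $\tilde M=J^*M$ is self-adjoint, so $J^*M=MJ$. Multiplying by $J$ on the left and by $J^*$ on the right gives $MJ^*=JM$. Thus $X=J-J^*$ satisfies
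\[
XM=-MX .
\]
It follows that $X$ maps $\ker(M-\mu)$ into $\ker(M+\mu)$. Since $M$ is unpaired, $X$ annihilates all but finitely many vectors of an orthonormal eigenbasis of $M$. Hence $JX=(J+I)(J-I)$ has finite rank. The kernel of $J+I$ is finite dimensional because $J-I$ is compact. Therefore $J-I$ has finite rank, and so does $\tilde U-U=U(J-I)$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:rank}]
Let the rank be less than $N$. For solutions of $(\Delta+k^2m)u=0$ and $(\Delta+k^2\tilde m)\tilde u=0$ near $\overline B$, put
\[
Q(u,\tilde u)=\int_B b\,u\,\tilde u\,dx .
\]
The function $\bar u$ solves the same equation as $u$. By Lemma \ref{lem:S}c, every $N\times N$ matrix $[Q(u_i,\tilde u_j)]$ is therefore singular.

\emph{The case $n\ge3$.} Fix a unit vector $\omega$ and complete it to an orthonormal triple $\omega,\omega_1,\omega_2$. For $s\in\R$ and large $\tau$, the vectors
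\[
\zeta_s^\pm=\pm\big(\tau\omega_1+i\sqrt{\tau^2-s^2}\,\omega_2\big)+is\omega
\]
satisfy $\zeta\cdot\zeta=0$. The sum $\zeta_s^++\zeta_t^-$ is purely imaginary and tends to $i(s+t)\omega$ as $\tau\to\infty$. For the corresponding solutions of Lemma \ref{lem:facts}d, $Q$ tends to $F(s+t)$, where $F(s)=\int b\,e^{is\omega\cdot x}dx$.

All $N\times N$ matrices $[F(s_i+t_j)]$ are thus singular, so the translates of $F$ span a finite dimensional space. This space contains the derivatives of $F$. Hence $F$ solves a nontrivial differential equation with constant coefficients. But $F$ is the Fourier transform of the integrable function $y\mapsto\int_{\omega\cdot x=y}b$. That function is annihilated by a nonzero polynomial, so it vanishes almost everywhere. As $\omega$ is arbitrary, $b=0$.

\emph{The case $n=2$.} We identify $\R^2$ with $\mathbb C$, assume $b\ne0$, and construct a nonsingular matrix.

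\emph{Step 1: the phase.} Let $p_1,\dots,p_N\in B$ be distinct density points of $\{b\ne0\}$. Take a polynomial $\phi_0$ with $\phi_0'=\prod_l(z-p_l)$, and put
\[
\phi=\phi_0-\zeta z,\qquad e_\tau=e^{i\tau(\phi+\bar\phi)} .
\]
For $\zeta$ in a small closed disc $Z$ about $0$, the zeros $z_l(\zeta)$ of $\phi'$ are simple, and each $z_l$ is a diffeomorphism of $Z$ onto a neighborhood of $p_l$. By the choice of the $p_l$, the set of $\zeta\in Z$ with $b(z_l(\zeta))\ne0$ for every $l$ has positive measure.

For $F\in C_c^\infty(B)$, stationary phase gives
\begin{equation}\label{eq:sp}
\tau\int e_\tau F-\sum_{l=1}^N\frac{\pi\,e_\tau(z_l)}{|\phi''(z_l)|}F(z_l)\longrightarrow0\qquad(\tau\to\infty),
\end{equation}
uniformly in $\zeta\in Z$. Both terms define operators $L^2(B)\to L^2(Z)$ that are bounded uniformly in $\tau$. For the first term this is Plancherel's theorem, and for the second it is a change of variables. So \eqref{eq:sp} holds in $L^2(Z)$ for every $F\in L^2(B)$.

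We can now fix a sequence $\tau\to\infty$ and one $\zeta$ such that all $b(z_l)$ are nonzero and \eqref{eq:sp} holds for the functions $F=b\,z^i\bar z^j$, $0\le i,j<N$. The matrix formed by the sums in \eqref{eq:sp} is a product of a Vandermonde matrix, an invertible diagonal matrix and the adjoint Vandermonde matrix. Its entries are bounded, and the modulus of its determinant is positive and independent of $\tau$. It therefore suffices to find solutions with
\begin{equation}\label{eq:goal}
\tau\,Q(u_i,\tilde u_j)=\tau\int e_\tau\,b\,z^i\bar z^j+o(1).
\end{equation}

\emph{Step 2: an estimate.} For $F\in W^{1,4}(\R^2)$ supported in $3B$ we claim that
\begin{equation}\label{eq:osc}
\Big|\tau\int \bar e_\tau F\Big|\le C\|F\|_{W^{1,4}} .
\end{equation}
For a fixed smooth $F$ this follows from stationary phase. After subtracting multiples of fixed bump functions, we may thus assume that $F(z_l)=0$ for all $l$. Morrey's inequality then gives $|F(z)|\le C\|F\|_{W^{1,4}}|z-z_l|^{1/2}$. Together with H\"older's inequality, this yields $\|F/\phi'\|_{W^{1,1}}\le C\|F\|_{W^{1,4}}$. Since $\partial\bar e_\tau=-i\tau\phi'\bar e_\tau$, one integration by parts proves \eqref{eq:osc}.

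\emph{Step 3: the solutions.} Let $\partial^{-1}$ and $\db^{-1}$ be the Cauchy transforms on $3B$. They are bounded from $L^4$ to $W^{1,4}$, and hence compact from $L^4$ to $L^\infty$. Choose $\chi\in C_c^\infty(3B)$ equal to $1$ on $2B$. Put $V=-k^2m/4$, $\tilde V=-k^2\tilde m/4$, and
\[
\mathcal Kw=\db^{-1}\big(\chi\bar e_\tau\,\partial^{-1}(e_\tau Vw)\big),\qquad
\tilde{\mathcal K}w=\partial^{-1}\big(\chi\bar e_\tau\,\db^{-1}(e_\tau\tilde Vw)\big).
\]
For each $F\in L^4$, both $e_\tau F$ and $\bar e_\tau F$ tend weakly to zero. The bounded family $\db^{-1}\chi\bar e_\tau$ therefore tends strongly to zero. Its product with the compact operator $\partial^{-1}$ tends to zero in norm. Thus $\|\mathcal K\|_{L^4\to L^4}\to0$, and the same holds for $\tilde{\mathcal K}$.

For large $\tau$ we can solve $w=z^i+\mathcal Kw$ and $\tilde w=\bar z^j+\tilde{\mathcal K}\tilde w$. Then $w\to z^i$ and $\tilde w\to\bar z^j$ in $L^4$. The functions $u_i=e^{i\tau\phi}w$ and $\tilde u_j=e^{i\tau\bar\phi}\tilde w$ satisfy $\partial\db u_i=Vu_i$ and $\partial\db\tilde u_j=\tilde V\tilde u_j$ in $2B$, which are the required equations. Moreover
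\[
u_i\tilde u_j=e_\tau\big(z^i\bar z^j+\tilde w\,\mathcal Kw+z^i\,\tilde{\mathcal K}\tilde w\big).
\]
By Fubini's theorem,
\[
\int e_\tau b\,\tilde w\,\mathcal Kw=-\int\bar e_\tau\,\chi F_1F_2,\qquad
F_1=\db^{-1}(e_\tau b\tilde w),\quad F_2=\partial^{-1}(e_\tau Vw).
\]
The functions $F_1$ and $F_2$ are bounded in $W^{1,4}$. They tend uniformly to zero, since the arguments of the Cauchy transforms tend weakly to zero. Hence $\|\chi F_1F_2\|_{W^{1,4}}\to0$, and the integral is $o(1/\tau)$ by \eqref{eq:osc}. The term containing $\tilde{\mathcal K}$ is treated in the same way. This proves \eqref{eq:goal} and gives the contradiction.
\end{proof}

In the next proof we use twice that a compact operator has arbitrarily small norm on a suitable subspace of finite codimension.

\begin{proof}[\bf Proof of Proposition \ref{prop:sign}]
Assume that $r$ itself satisfies a) or b) of Definition \ref{def:sign}. The argument for $-r$ is the same with the signs reversed. We claim that, for any background,
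\begin{equation}\label{eq:pos}
\int r\,|Th|^2\ge\frac12\int|r|\,|Th|^2>0
\end{equation}
for all $h\ne0$ in a subspace of finite codimension.

The strict inequality is Lemma \ref{lem:S}b, and the first one is obvious in case a). In case b), interior elliptic regularity shows that the restriction of solutions from $L^2(\Omega)$ to $L^2(K)$ is compact. For $h$ in a subspace of finite codimension, $u=Th$ therefore satisfies
\[
\int r_-|u|^2\le\|r\|_\infty\|u\|_{L^2(K)}^2\le\frac\delta3\|u\|^2_{L^2(\Omega\setminus K)}\le\frac13\int r_+|u|^2 ,
\]
where $r_\pm$ are the positive and negative parts of $r$. This gives \eqref{eq:pos}.

By \eqref{eq:pos}, the operator $M$ has only finitely many nonpositive eigenvalues, counted with multiplicity. Its positive eigenvalues have finite multiplicity, so it is unpaired.

For $M'$, put $G=(I-G_0q)^{-1}G_0$ and $u=T[m+r]h$. Then $Th=u-k^2Gru$, and \eqref{eq:diff} gives
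\[
\ip{(\sin\Theta)h}{h}=k^2\Re\ip{ru}{Th}=k^2\Big(\int r|u|^2-k^2\Re\ip{ru}{Gru}\Big).
\]
We apply \eqref{eq:pos} with the background $m+r$ to the first term. The operator $|r|^{1/2}G|r|^{1/2}$ is compact, so
\[
k^2|\ip{ru}{Gru}|\le\frac14\int|r||u|^2
\]
for $h$ in a subspace of finite codimension. Thus $\sin\Theta$ is strictly positive on a subspace of finite codimension. All but finitely many eigenvalues of $\Theta$, counted with multiplicity, then lie in $(0,\pi)$. Hence $M'$ is unpaired.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:generic}]
On $L^2(\Sp)\otimes L^2(\Sp)$ define
\[
L_1(r)=M\otimes I+I\otimes M,\qquad L_\infty(r)=e^{i\Theta}\otimes e^{i\Theta}-I .
\]
Let $\mathcal E(m)$ be the set of $r$ for which one of these operators has a nontrivial kernel.

a) If $\mu$ and $-\mu$ are eigenvalues of $M$, the tensor product of corresponding eigenvectors lies in $\ker L_1(r)$. The same holds for $M'$ and $L_\infty(r)$. So for $r\notin\mathcal E(m)$ there are no such pairs at all.

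b) Suppose that, for one value of $j$ and uncountably many $t$, there is a unit vector $X_t\in\ker L_j(r_0+t\rho)$. The pairs $(t,X_t)$ form an uncountable subset of a separable metric space, so one of them is not isolated. We thus have a value $t$ and a sequence $s\to t$, with $s\ne t$, along which $X_s\to X_t$.

If $j=1$, put $\Pi=T^*\rho T$. By self-adjointness,
\[
0=\ip{(L_1(r_0+s\rho)-L_1(r_0+t\rho))X_s}{X_t}=(s-t)\ip{(\Pi\otimes I+I\otimes\Pi)X_s}{X_t}.
\]
If $j=\infty$, let $S_t$ and $T_t$ belong to the background $m+r_0+t\rho$, and put $\Pi=T_t^*\rho T_t$. The vector $X_s$ is fixed by the unitary operator $S^*S_s\otimes S^*S_s$, and likewise for $X_t$. Hence
\[
0=\ip{(S_t^*S_s\otimes S_t^*S_s-I)X_s}{X_t},\qquad S_t^*S_s=I+ik^2(s-t)T_t^*\rho T_s .
\]
In both cases we divide by $s-t$ and pass to the limit, obtaining
\[
\ip{(\Pi\otimes I+I\otimes\Pi)X_t}{X_t}=0 .
\]
This is impossible, because all eigenvalues of $\Pi$ are positive by Lemma \ref{lem:S}b.

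c) Let $(Y_i)$ be a dense sequence of unit vectors. The set $\mathcal E(m)$ is the union over $i$ and $j$ of the sets
\[
\big\{r:\ L_j(r)X=0\text{ for some }X\text{ with }\|X\|\le1,\ |\ip{X}{Y_i}|\ge\tfrac12\big\}.
\]
These sets are closed in $L^\infty(B)$, since $L_j(r)$ is norm continuous in $r$ and the unit ball is weakly compact. By b) with $\rho=1$, they have empty interior in each of the spaces listed.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
The operators $M$ and $M'$ are unpaired by Propositions \ref{prop:sign} and \ref{prop:generic}. We first show that $\tilde S-S$ has finite rank.

If $j=1$, Proposition \ref{prop:fact} gives $SM=\tilde S\tilde M$, and Proposition \ref{prop:divide} applies directly. If $j=\infty$, we have $S'M'=\tilde S'\tilde M'$. Then $\tilde S'-S'$ has finite rank, and $M'^2=\tilde M'^2$. Since
\[
S=S'e^{-i\Theta/2}=S'(I-M'^2)^{1/2}-iS'M',
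\]
the difference $\tilde S-S=(\tilde S'-S')(I-M'^2)^{1/2}$ has finite rank too.

By \eqref{eq:diff}, the operator $T^*(\tilde m-m)\tilde T$ has finite rank. Proposition \ref{prop:rank} gives $\tilde m=m$.

It remains to compare the reflectivities. If $j=1$, then $\tilde M=M$, that is, $T^*(\tilde r-r)T=0$. If $j=\infty$, then $S[m+\tilde r]=S[m+r]$, and \eqref{eq:diff} gives $T[m+r]^*(\tilde r-r)T[m+\tilde r]=0$. In both cases $\tilde r=r$ by Proposition \ref{prop:rank}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:stab}]
We have $E(E^*E+\eta)^{-1/2}=SM(M^2+\eta)^{-1/2}$. This tends strongly to $S$, since all eigenvalues of $M$ are positive.

For the estimate, note first that $(I-G_0q)^{-1}$ is bounded uniformly for $\|m\|_\infty\le\Lambda$. Otherwise there are unit vectors $u_i$ and a bounded sequence of real $q_i$ with $u_i-G_0q_iu_i\to0$. Along a subsequence, $u_i\to u$ in norm and $q_i\to q$ weak-$*$. Then $u=G_0qu$, which contradicts Lemma \ref{lem:facts}a.

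Consequently $Th$ extends to a solution on $2B$ of norm at most $C\|h\|$. For $\|h\|=1$, Lemma \ref{lem:facts}c gives
\begin{equation}\label{eq:small}
\|Th\|\le C\ip{Mh}{h}^{\beta/2}.
\end{equation}

Let $\epsilon=\|E-\tilde E\|$, which is at most $C$. The inequality $\|A^{1/2}-\tilde A^{1/2}\|\le\|A-\tilde A\|^{1/2}$ for nonnegative operators gives $\|M-\tilde M\|\le C\epsilon^{1/2}$. Put $Y=S^*\tilde S-I$. Then
\[
\|YM\|=\|\tilde S(M-\tilde M)+\tilde E-E\|\le C\epsilon^{1/2}.
\]
The operator $Y$ is compact and normal. It therefore has a unit eigenvector $h$ with $Y^*h=\bar yh$ and $|y|=\|Y\|=\|\tilde S-S\|$. By \eqref{eq:diff} and \eqref{eq:small},
\[
|y|=\|Y^*h\|\le C\|Th\|\le C\ip{Mh}{h}^{\beta/2}.
\]
On the other hand, $|y|\ip{Mh}{h}=|\ip{YMh}{h}|\le C\epsilon^{1/2}$. Hence $|y|^{1+2/\beta}\le C\epsilon^{1/2}$.
\end{proof}

We turn to Theorem \ref{thm:time}. Let $\Sigma$ be the bundle of $g$-unit vectors over $O$, which is the same for both speeds. For $v\in\Sigma$, let $\gamma_v$ be the $g$-geodesic with initial velocity $v$. We call $(v,v',t)\in\Sigma\times\Sigma\times(0,2D)$ an \emph{echo} of $c$ if
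\begin{equation}\label{eq:echo}
\gamma_v(a)=\gamma_{v'}(t-a)\quad\text{for some }a\in[0,t].
\end{equation}
The echoes form a relatively closed set. An echo is \emph{simple} if \eqref{eq:echo} has exactly one solution $a$, and $0<a<t$.

\begin{lemma}\label{lem:echo}
There is a residual set of $r\in C_b^l(\R^n)$ with the following property. If $(\tilde c,\tilde r)$ is as in Theorem \ref{thm:time}, then every simple echo of $c$ is an echo of $\tilde c$.
\end{lemma}

\begin{proof}
It is enough to find a residual set for one simple echo $(v,v',t)$. We can then intersect these sets over a countable dense family of simple echoes, because the echoes of $\tilde c$ form a closed set.

We use Gaussian beams \cite{Ralston,KKL}, and write $s$ for time. Given a unit speed geodesic $\gamma$ on $[0,t]$ and a sign, there are functions $U_\lambda=e^{i\lambda\varphi}A_\lambda$ supported in any prescribed neighborhood of the curve $(s,\gamma(s))$, with the following properties:
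\begin{itemize}
\item $PU_\lambda=O(\lambda^{-\infty})$ with all derivatives, and $A_\lambda\sim A_0+\lambda^{-1}A_1+\cdots$;
\item on the curve, $\varphi=0$, $\partial_s\varphi=\pm1$ and $A_0\ne0$;
\item $\Im\varphi\ge C^{-1}|x-\gamma(s)|^2$.
\end{itemize}
Modulo $O(\lambda^{-\infty})$, the beam is obtained from its initial Taylor coefficients by solving ordinary differential equations along the curve.

Take a beam along $\gamma_v$ with the sign $-$. Let $\chi(s)$ vanish near $s\le0$ and equal $1$ for $s\ge\epsilon$, where $\epsilon<\min(a,t-a)$ is small. For a thin beam, $f_\lambda=[P,\chi]U_\lambda$ is supported in $(0,2D)\times O$. By energy estimates, its direct wave is $u_0=\chi U_\lambda+O(\lambda^{-\infty})$ on $[0,t]$.

In the same way, take a beam along $\gamma_{v'}(t-s)$ with the sign $+$, and cut it off in $[t-\epsilon,t)$. This gives a source $f'_\lambda\in C_c^\infty((0,t)\times O)$. The solution of $Py_\lambda=f'_\lambda$ that vanishes for $s\ge t$ equals the truncated beam up to $O(\lambda^{-\infty})$. Integration by parts gives
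\[
\iint(\mathcal B[c,r]f_\lambda)\,f'_\lambda\,dx\,ds=\int r\,\kappa_\lambda\,dx,\qquad
\kappa_\lambda(x)=-\int_0^t(\partial_s^2u_0)\,y_\lambda\,ds .
\]
The functions $\kappa_\lambda$ are supported in a fixed compact set.

At $x_*=\gamma_v(a)$, the sum of the two phases is real only for $s=a$, since the echo is simple. There it is stationary in $s$, and its second derivative has positive imaginary part. Stationary phase gives $|\kappa_\lambda(x_*)|\ge C^{-1}\lambda^{3/2}$ for large $\lambda$, while $|\nabla\kappa_\lambda|\le C\lambda^3$. Testing with a bump function of radius $\lambda^{-2}$ at $x_*$ shows that the functional $r\mapsto\int r\kappa_\lambda$ has norm at least $C^{-1}\lambda^{-2n-2l}$ on $C_b^l$. By the Banach--Steinhaus theorem, for $r$ in a residual set the sequence
\begin{equation}\label{eq:unb}
\lambda^{2n+2l+1}\int r\,\kappa_\lambda\,dx,\qquad\lambda\in\mathbb N,
\end{equation}
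is unbounded. This set does not depend on $(\tilde c,\tilde r)$.

Since $\tilde c=c$ on $O$, the same sources generate for the speed $\tilde c$ beams along the curves $(s,\tilde\gamma_v(s))$ and $(s,\tilde\gamma_{v'}(t-s))$. If $(v,v',t)$ is not an echo of $\tilde c$, these curves are disjoint. Then $\int\tilde r\,\tilde\kappa_\lambda\,dx=O(\lambda^{-\infty})$. As the data agree, this contradicts the unboundedness of \eqref{eq:unb}.
\end{proof}

Lemma \ref{lem:echo} gives an inclusion in one direction only, but that is enough. The localization in Step 1 below follows \cite{KLU}, and recovering the speed along a reference ray is in the spirit of \cite{Dix}.

\begin{proof}[\bf Proof of Theorem \ref{thm:time}]
Let $r$ be as in Lemma \ref{lem:echo}, and fix $x_0\in O$. Let $R>0$ be the supremum of the radii of the open $g$-balls about $x_0$ on which $\tilde c=c$. Suppose that $R<D$. We shall show that $\tilde c=c$ near every point $x$ with $\operatorname{dist}_g(x_0,x)=R$. These points form a compact set, so this contradicts the definition of $R$.

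\emph{Step 1: localization.} The balls of radius $R$ about $x_0$ coincide for the two metrics, so a $g$-minimizing geodesic from $x_0$ to $x$ is also $\tilde g$-minimizing. Delete a short initial piece of it. We obtain $v_0\in\Sigma$ and $0<s_0<R$ such that $\gamma_{v_0}=\tilde\gamma_{v_0}$ on $[0,s_0]$. In both metrics this segment is the only shortest path from its initial point to $x$.

For either metric, the only solution of \eqref{eq:echo} for the triple $(v_0,v_0,2s_0)$ is $a=s_0$. Otherwise, by symmetry, there is a solution $a<s_0$. Follow the geodesic from $0$ to $a$, and then backwards from $2s_0-a$ to $s_0$. This path has length $s_0$, so it is the minimizing segment. But it arrives at $x$ with the opposite velocity, which is absurd.

By compactness, for triples close to $(v_0,v_0,2s_0)$ every solution $a$ is close to $s_0$. There the map $a\mapsto\gamma_v(a)-\gamma_{v'}(t-a)$ is injective, since its derivative is close to $2\dot\gamma_{v_0}(s_0)$. So each such triple has at most one solution, for either metric.

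\emph{Step 2: comparison of the rays.} Consider the submersions $\pi(v,s)=\gamma_v(s)$ and $\tilde\pi(v,s)=\tilde\gamma_v(s)$ near $(v_0,s_0)$. Let $\xi\in\ker d\pi_{(v,s)}$. Choose a curve $(v^\epsilon,s^\epsilon)$ in a fiber of $\pi$ that passes through $(v,s)$ at $\epsilon=0$ with tangent $\xi$. The triple $(v^\epsilon,v,s^\epsilon+s)$ is a simple echo of $c$, and hence an echo of $\tilde c$. Thus
\[
\tilde\pi(v^\epsilon,s^\epsilon+\sigma_\epsilon)=\tilde\pi(v,s-\sigma_\epsilon)
\]
for some $\sigma_\epsilon$. Uniqueness of the solution at $\epsilon=0$ implies that $\sigma_\epsilon\to0$. Taylor's formula gives
\[
\epsilon\,d\tilde\pi(\xi)+2\sigma_\epsilon\,\dot{\tilde\gamma}_v(s)=o(|\epsilon|+|\sigma_\epsilon|).
\]
Hence $\sigma_\epsilon=O(\epsilon)$, and $d\tilde\pi(\xi)$ is parallel to $\dot{\tilde\gamma}_v(s)$.

Let $\delta s$ and $\delta y$ be the variations, along $\xi$, of the length and of the initial point. The metrics agree on $O$, so the first variation formula gives
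\[
\ip{d\tilde\pi(\xi)}{\dot{\tilde\gamma}_v(s)}_{\tilde g}=\delta s+\ip{\delta y}{v}_g=\ip{d\pi(\xi)}{\dot\gamma_v(s)}_g=0 .
\]
Therefore $d\tilde\pi(\xi)=0$. It follows that $\tilde\pi=\psi\circ\pi$ near $(v_0,s_0)$, for a smooth map $\psi$ defined on a small ball about $x$.

\emph{Step 3: $\psi$ is the identity.} Differentiating in $s$ gives $d\psi(\dot\gamma_v(s))=\dot{\tilde\gamma}_v(s)$. The vectors $\dot\gamma_v(s)$ fill an open subset of the unit sphere bundle of $g$. Two quadratic forms that agree on an open cone are equal, so $\psi^*\tilde g=g$ near $x$.

Thus $\psi$ is conformal for the Euclidean metric. It is holomorphic or antiholomorphic if $n=2$, and a M\"obius map if $n\ge3$, by Liouville's theorem. In either case it is real analytic. For $s<s_0$, the geodesics close to $\gamma_{v_0}|_{[0,s]}$ stay in the open ball of radius $R$, where the speeds agree. So $\psi$ is the identity near $\gamma_{v_0}(s)$ when $s<s_0$ is close to $s_0$. By analyticity it is the identity near $x$, and $\tilde c=c$ there.

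We conclude that $R\ge D$ for every $x_0\in O$, which is the theorem.
\end{proof}

\section{An example and comments}

The mechanism of Theorem \ref{thm:main} is easy to see among radial media. On spherical harmonics of degree $l$, the operator $S$ is multiplication by $e^{2i\delta_l}$, where $\delta_l$ is the phase shift of the background. The operator $M$ is multiplication by a real number $\mu_l$, so the data are the products $e^{2i\delta_l}\mu_l$. If $r$ has an outer sign, then $\mu_l\ne0$ for large $l$, and the data give $e^{2i\delta_l}$ up to sign. Since $e^{2i\delta_l}\to1$, all but finitely many of these numbers are determined. Proposition \ref{prop:rank} shows that the remaining ones are not needed.

\paragraph{Comments.}
\begin{enumerate}
\item Some condition on the reflectivity is necessary, because $r=0$ gives zero data for every background. We do not know whether identification can fail for a nonzero $r\in\mathcal E(m)$ that has no outer sign.
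\item Theorem \ref{thm:stab} uses the full far field operator $E$, and it reduces the recovery of $m$ to the classical inverse medium problem. Passing to $E$ from small sets $O_s$ and $O_r$ requires analytic continuation, for which we claim no stability.
\item Theorems \ref{thm:main} and \ref{thm:stab} use that the coefficients are real, so they do not cover absorbing media.
\item Theorem \ref{thm:time} identifies the speed only. It does not address the remaining linear problem for $r$ with a finite recording time.
\end{enumerate}

\end{document}
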